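\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\def\zz{{\bf Z}}
\def\nn{{\bf N}}
\def\rr{{\bf R}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\calw}{\mathcal{W}}
\newcommand{\cali}{\mathcal{I}}

\title{The 4--Genus of Connected Sums: Irrational Growth and Prescribed Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kim and Livingston asked whether an algebraically slice knot $K$ can satisfy $g_4(nK)=ng_4(K)\ne 0$ for all $n>0$ in the topological category. We first construct such a knot, with $g_4(K)=1$.

We then prove a realization theorem. For every seminorm $f$ on $\rr^r$ whose values at lattice points can be rounded up in polynomial time, there are algebraically slice knots $K_1,\ldots,K_r$ such that the smooth and topological 4--genera of $a_1K_1\#\cdots\#a_rK_r$, $a_j\ge0$, both equal $\lceil f(a)\rceil$ plus a fixed integer multiple of $a_1+\cdots+a_r$. Consequently the stable 4--genus can be transcendental, and its unit ball on the span of two knots need not be a polygon. This answers three questions of Livingston.
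\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior of the 4--ball genus under repeated connected sum. The 4--genus $g_4$ can be defined with smooth or with locally flat surfaces. All the surfaces we construct are smooth and all our obstructions apply to locally flat surfaces, so each result below holds in both categories.

\vskip.1in
\noindent{\em Multiples of an Algebraically Slice Knot.} If a signature detects $g_4(K)$, then $g_4(nK)=ng_4(K)$ for all $n$. Kim and Livingston~\cite[Section 6]{kl} raised the question of whether this equality can hold topologically for a knot that is algebraically slice but not slice. (As they explain, the Ozsv\'ath-Szab\'o invariant gives smooth examples.) Using Gilmer's bound~\cite{gil}, they found for each $\epsilon>0$ an algebraically slice knot with $g_4(nK)>(1-\epsilon)ng_4(K)$. Our first result removes the $\epsilon$.

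\begin{thm}\label{basic}
There is an algebraically slice knot $K$ with $g_4(nK)=n$ for all $n\ge0$.
\end{thm}

The method leads to a much more general statement, which is our main result. Write $\nn=\{0,1,2,\ldots\}$, and $|a|=a_1+\cdots+a_r$ for $a\in\nn^r$.

\begin{thm}\label{mainthm}
Let $f$ be a seminorm on $\rr^r$ such that $\lceil f(a)\rceil$, for $a\in\nn^r$, can be computed in time polynomial in the number of binary digits of $a$. Then there are algebraically slice knots $K_1,\ldots,K_r$ and an integer $B$ such that, for all $a\in\nn^r$,
$$g_4(a_1K_1\#\cdots\#a_rK_r)=B|a|+\lceil f(a)\rceil.$$
\end{thm}

\vskip.1in
\noindent{\em The Stable 4--Genus.} Livingston~\cite{liv} introduced $g_{st}(K)=\lim g_4(nK)/n$, a seminorm on the rationalized concordance group. He asked whether $g_{st}(K)$ is always rational, whether it can differ from $g_4(nK)/n$ for every $n$, and whether its unit ball on the span of finitely many knots is a finite sided polyhedron~\cite[Questions 3, 4, 5]{liv}. The Casson-Gordon estimates of Livingston and of Iltgen~\cite{ilt} show that $g_{st}$ need not be an integer, but they only confine it to an interval, and Iltgen asked for a noninteger value that can be computed exactly. Theorem~\ref{mainthm} settles all of these questions.

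\begin{cor}\label{irr}
Let $\alpha$ be $\pi$ or any nonnegative real algebraic number. There are an algebraically slice knot $K$ and an integer $B$ with $g_4(nK)=Bn+\lceil\alpha n\rceil$ for all $n\ge0$. Thus $g_{st}(K)=B+\alpha$.
\end{cor}

\begin{cor}\label{round}
There are algebraically slice knots $K_1$ and $K_2$ on whose span the unit ball of $g_{st}$ is not a polygon.
\end{cor}

\begin{cor}\label{undec}
No algorithm decides, given a knot $K$, whether $g_4(nK)=ng_4(K)$ for all $n\ge0$.
\end{cor}

For comparison, stable commutator length is rational in free groups~\cite{cal} and can be transcendental in finitely presented groups~\cite{zhu}. Our integer $B$ is very large, and we do not address the question in~\cite{liv} of whether $g_{st}$ vanishes only on torsion.

\vskip.1in
\noindent{\em The Method.} Gilmer's theorem has two parts. A surface of small genus yields a large space of characters, and on that space the Casson-Gordon signatures are small. We arrange for both inequalities to be sharp on the same surface. This is what eliminates the $\epsilon$. We then associate knots to Wang tiles, in such a way that planar arrangements of tiles give surfaces in the 4--ball. Conversely, from the characters supplied by any surface of small genus we recover an arrangement with few errors. The tiles carry out a computation of $f$ in which each error has a bounded effect.

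Several ingredients are borrowed. The selection of characters by Gauss-Jordan elimination is used in~\cite{kl,liv}, and averaging over characters in~\cite{ilt}. The first step of our lower bound is a density increment argument of the kind familiar from~\cite{mes}. The simulation of Turing machines by tiles is classical~\cite{rob}. Tiles were used to realize prescribed real numbers as entropies in~\cite{hm}, and were related to a Thurston-type seminorm in~\cite{cgg}.

\section{Background on Casson-Gordon signatures}\label{back}

Throughout, $p=11$ and $\zeta=e^{2\pi i/p}$. We fix a transcendental number $s$ on the unit circle that is closer to $i$ than any 66th root of unity is. Let $\Sigma(K)$ be the 2--fold branched cover of $K$ and let $H(K)=H^1(\Sigma(K);\zz_p)$. We view $H(K)$ as the space of Fox $p$--colorings of $K$ modulo constant colorings. A coloring $\chi$ gives a unitary representation $\alpha_\chi$ of the fundamental group of the zero surgery $S^3_0(K)$, sending a meridian of color $a$ to
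$$s\begin{pmatrix}0&\zeta^a\\ \zeta^{-a}&0\end{pmatrix}.$$
This factors through $\zz_p\rtimes\zz$, and the representation extends in the evident way to $\zz_{p^k}\rtimes\zz$. For some $n>0$, the union of $n$ copies of $S^3_0(K)$ bounds a topological 4--manifold $W$ over one of these groups, and
$$\sigma(K,\chi)=\tfrac1n\big(\sign_{\alpha}W-2\sign W\big)$$
is independent of the choices. It is the signature at $s^2$ of the Casson-Gordon Witt class~\cite{cg}, plus the ordinary signature of $K$. We normalize the Tristram-Levine signature $\sigma_\omega$ to be the analogous defect for the representation sending meridians to $\omega$. The following facts are standard.

\begin{enumerate}
\item $\sigma(K,0)=\sigma_s(K)+\sigma_{-s}(K)$, and $\sigma(K,\chi)$ is additive under connected sum~\cite{lit}.

\item Let $\eta$ be an unknotted curve having even linking number with $K$. Tie a knot $J$, with zero framing, in the strands passing through $\eta$. This does not change $H_1(\Sigma(K))$, and it adds $\sigma_{\omega_1}(J)+\sigma_{\omega_2}(J)$ to $\sigma(K,\chi)$, where $\omega_1,\omega_2$ are the eigenvalues of $\alpha_\chi(\eta)$~\cite{lit}.

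\item Let $W$ be a compact connected manifold with $H_1(W)=\zz$, and let $\alpha$ come from a lift of $\pi_1(W)\to\zz$ to $\zz_{p^k}\rtimes\zz$. Since $s$ is transcendental, $H_0(W;\alpha)=H_1(W;\alpha)=0$~\cite[Lemma 4]{cg}. In particular, $S^3_0(K)$ and the exterior of $K$ are acyclic with $\alpha_\chi$ coefficients.
\end{enumerate}

Gilmer's theorem~\cite{gil} is usually stated for the signature at $1$. We include a proof of the version we need.

\begin{thm}[Gilmer's Theorem]\label{gilmer}
Suppose that the $p$--primary part of $H_1(\Sigma(K))$ is a $\zz_p$--vector space and that $K$ bounds a locally flat surface $F$ of genus $g$ in $B^4$. Then there is a subspace $D\subset H(K)$ such that
$$\dim D\ge\tfrac12\dim H(K)-g,\qquad |\sigma(K,\chi)|\le4g\ \text{ for all }\chi\in D.$$
\end{thm}

\begin{proof}
Let $V$ be the 2--fold cover of $B^4$ branched over $F$, with boundary $\Sigma=\Sigma(K)$. It has $b_1=b_3=0$ and $b_2=2g$. Localize homology at $p$. Let $D$ be the annihilator of the kernel of $H_1(\Sigma)\to H_1(V)$, and let $d=\dim D$. By duality, the torsion subgroups of $H_2(V,\Sigma)$ and $H_2(V)$ have orders $|H_1(V)|$ and $|H_1(V,\Sigma)|$. As $H_2(V)$ injects into $H_2(V,\Sigma)$, the torsion of $H_2(V,\Sigma)$ has image in $H_1(\Sigma)$ of order $|H_1(V)|/|H_1(V,\Sigma)|=p^d$. That image and $2g$ further elements generate the kernel. Hence $\dim H(K)-d\le d+2g$.

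Let $X$ be the exterior of $F$, framed so that $H_1(F\times\{1\})\to H_1(X)$ is zero. Form $W$ by attaching the product of a genus $g$ handlebody with $S^1$ along $F\times S^1$. Then $\partial W=S^3_0(K)$, the map $H_1(\partial W)\to H_1(W)$ is an isomorphism, and $W$ has Euler characteristic $2g$. The intersection form of $W$ is nonsingular of rank $2g$. It vanishes on the image of $H_2(X)$, which has rank $g$, so $\sign W=0$.

Each $\chi\in D$ extends to a character of $H_1(V)$ of $p$--power order. The deck transformation acts on $H_1(V)$ by $-1$, so $\alpha_\chi$ extends over $X$ through some $\zz_{p^k}\rtimes\zz$. A loop in $F\times\{1\}$ maps to an element of $\zz_{p^k}$ that commutes with the meridian, and so maps trivially. Thus $\alpha_\chi$ extends over $W$. By fact (3) and duality, the twisted homology of $W$ is concentrated in degree 2, where it has dimension $4g$.
\end{proof}

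Suppose that $\alpha$ is a unitary representation for which the exterior of $K$ is acyclic, and that $\alpha$ is trivial on each component of a framed link in that exterior. The components then bound twisted chains, so the link has a hermitian {\em twisted linking matrix} $\Lambda$. This is the twisted intersection form of the trace of surgery on the link. Let $\nu(\Lambda)$ denote its number of positive eigenvalues.

A {\em band} of $K$ is an embedded rectangle meeting $K$ exactly in two opposite sides, which $K$ traverses in opposite directions. Its {\em meridian} is a small 0--framed circle around it. To {\em cut} the band is to replace those two sides by the other two, which is a saddle move. The difference of the colors on the two sides is a linear function on $H(K)$, well defined up to sign. We denote it by the same letter as the band. Thus $\alpha_\chi$ has eigenvalues $\zeta^{\pm x(\chi)}$ on the meridian of a band $x$.

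\begin{lem}\label{bands}
Suppose that cutting some disjoint bands turns $K$ into an unlink, and let $g$ be the genus of the resulting surface in $B^4$.
\begin{enumerate}
\item[(a)] If $\chi$ vanishes on these bands, then $|\sigma(K,\chi)|\le4g$.
\item[(b)] For $t=\pm s$, let $\Lambda_t$ be the twisted linking matrix of the meridians of the bands, for the representation sending meridians of $K$ to $t$. Then $\sigma_t(K)+2\nu(\Lambda_t)=2g$.
\end{enumerate}
\end{lem}

\begin{proof}
Define $X$ and $W$ as above. Starting from the exterior of $K$, one builds $X$ by attaching 2--handles along the meridians of the bands, followed by 3-- and 4--handles. In case (a) the representation therefore extends over $X$, and the previous proof applies.

For (b), the knot exterior, $F\times S^1$, and the piece attached to form $W$ are all acyclic with $t$ coefficients. Hence the 2--handles give a spanning set for $H_2(W;t)$. The intersection form on this set is $-\Lambda_t$, with the sign due to the handles being attached inward. The form on $H_2(W;t)$ is nonsingular of rank $2g$ and has signature $\sigma_t(K)$. So it has $g-\sigma_t(K)/2$ negative eigenvalues.
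\end{proof}

\section{The Building Blocks}\label{blocks}

\subsection{Two companions}
Define even functions $\phi,\delta\colon\zz_p\to\zz$ by $\phi(0)=\delta(0)=0$ and
$$\phi(\pm1)=4,\qquad\phi(z)=-1\ \ (z\ne0,\pm1),\qquad\delta(z)=1\ \ (z\ne0).$$
Notice that $\phi$ has mean zero. By~\cite{cl}, the signatures $\sigma_\omega$ for $\omega$ in the open upper semicircle are linearly independent on knots. Hence, for some integer $M>0$, there are knots $J$ and $J'$ with
$$2\sigma_{\zeta^z}(J)=2\sigma_{s^2\zeta^z}(J)=M\phi(z),\qquad2\sigma_{\zeta^z}(J')=M\delta(z)\qquad(z\in\zz_p).$$
After adding each of these knots to its reverse, we may assume that both are reversible. By passing to multiples we can make $M$ as large as we please.

\subsection{Polygon knots}
We use tangles in $I\times D^2$ with three endpoints at each end, the first two oriented forward and the third backward. The {\em corner tangle} with twist $e$ is the braid in which the first two strands make $e$ half twists. In the {\em side tangle} the first strand runs straight across, and at each end the second and third endpoints are joined by a trivial arc. These two arcs are the sides of a flat band, and cutting that band gives the trivial braid.

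Take an oriented polygon with $k\ge1$ corners, and assign to each corner $c$ a twist $e_c\in\{\pm11,\pm33\}$. Compose the corner and side tangles in their cyclic order and form the closure. The resulting {\em polygon knot} is the connected sum of the torus knots $T(2,e_c)$. Its space of colorings has one coordinate $z_c$ for each corner, the difference of the colors of the two twisted strands. On a circle around those strands, $\alpha_\chi$ has eigenvalues $s^2\zeta^{\pm z_c}$. The band on the side from $c$ to $c'$ gives the function $z_c-z_{c'}$.

Choose the handedness of the twists so that $T(2,11)$ has positive signature. Counting roots of the Alexander polynomial between $1$ and $i$ gives
\begin{equation}\label{torus}
\sigma_{\pm s}(T(2,11))=6,\qquad\sigma_{\pm s}(T(2,-33))=-16.
\end{equation}
Let $Z$ be the polygon knot with twists $-11,-11,-11,33$. Cutting its four bands leaves a 3--component unlink, and so gives a surface of genus 1.

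\subsection{Making a signature sharp}
Let $R$ be the boundary of a disk with two unknotted bands and Seifert matrix $\left(\begin{smallmatrix}0&6\\5&0\end{smallmatrix}\right)$. Then $H_1(\Sigma(R))=\zz_p\oplus\zz_p$, and the two bands give coordinates on $H(R)$. Cutting both bands gives a surface of genus 1. Cutting either one gives a slice disk, so by Lemma~\ref{bands}(a), $\sigma(R,\chi)=0$ whenever one coordinate of $\chi$ is zero.

Let $Y$ be $R$ or $Z$. Form $R\#Y$, and call the bands of the first summand $x$ and $x'$. When $Y=R$, call its bands $y$ and $w$. For each band $\beta$ of $Y$, isotope the knot so that a segment of $x$ and a segment of $\beta$ form a trivial tangle in a ball, using disjoint balls for different $\beta$. Regard this ball as a regular neighborhood of a standard punctured torus $\Theta_\beta$ together with its two compressing disks, with $x$ piercing one disk and $\beta$ the other. Thus the meridians of $x$ and $\beta$ form a symplectic basis on $\Theta_\beta$.

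Take $m$ parallel copies of each $\Theta_\beta$ and perform $-1$ surgery on all of their boundaries. These curves form an unlink, so we obtain a knot $G(Y)$ in $S^3$, and it inherits the bands of $R\#Y$. If either $x$ or $\beta$ is cut, then $\Theta_\beta$ compresses to a disk in the complement, and the surgeries in that ball have no effect.

\begin{lem}\label{sharp}
The knots $G(Y)$ and $R\#Y$ have the same algebraic concordance class, the same group $H_1(\Sigma)$, and the same colorings. If $m$ is sufficiently large, then
\begin{enumerate}
\item[(a)] $\sigma(G(Y),\chi)\ge\sigma(R\#Y,\chi)$ for every $\chi$;
\item[(b)] $\sigma(G(Y),\chi)=4$ if $x(\chi)\ne0$, $x'(\chi)=0$, and $\chi$ is trivial on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
The surgery curves bound disjoint surfaces that lift to the infinite cyclic cover. The Blanchfield form is therefore unchanged, and so are the algebraic concordance class and $H_1(\Sigma)$. Each $\alpha_\chi$ is abelian on $\Theta_\beta$. It is thus trivial on the surgery curves and extends over the trace of the surgery. This identifies the colorings.

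Let $\Lambda$ be the twisted linking matrix of the 0--framed curves $\partial\Theta_\beta$. The trace has ordinary intersection form $-I$. Its twisted form is $-I+\Lambda\otimes E$, where $E$ is the $m\times m$ matrix of ones. Each eigenvalue of the latter form is $-1$ or $-1+m\lambda$, with $\lambda$ running once through the eigenvalues of $\Lambda$. There are only finitely many $\chi$, so for large $m$,
$$\sigma(G(Y),\chi)=\sigma(R\#Y,\chi)+2\nu(\Lambda).$$
This proves (a).

In case (b), let $\eta_x$ and $\eta_\beta$ be the two meridians on $\Theta_\beta$. Then $\alpha_\chi(\eta_\beta)=I$ and $\alpha_\chi(\eta_x)-I$ is invertible. In the twisted homology of $\Theta_\beta$, the commutator $\partial\Theta_\beta$ equals $(\alpha_\chi(\eta_x)-I)\eta_\beta$, up to an invertible factor. All framings are given by pushing off $\Theta_\beta$, so $\Lambda$ is congruent to the twisted linking matrix of the $\eta_\beta$. That matrix can be computed in the exterior of $Y$, where $\alpha_\chi$ is the sum of the acyclic representations given by $s$ and $-s$. Hence $\Lambda$ is congruent to $\Lambda_s\oplus\Lambda_{-s}$, in the notation of Lemma~\ref{bands}(b) for $Y$. Since $\sigma(R\#Y,\chi)=\sigma_s(Y)+\sigma_{-s}(Y)$, that lemma with $g=1$ gives the value $2+2$.
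\end{proof}

Fix such an $m$. Fix also $C_0\ge4$ bounding $|\sigma(\,\cdot\,,\chi)|$ for all colorings of the four knots $T(2,11)$, $T(2,-33)$, $G(R)$ and $G(Z)$.

\section{The Basic Example}

\begin{proof}[Proof of Theorem~\ref{basic}]
Take $M\ge32+2C_0$, and form $K$ from $G(R)$ by tying $J'$ in each of the bands $x'$, $y$ and $w$. Like $R\#R$, this knot is algebraically slice. Cutting those three bands leaves a 2--component unlink, so $g_4(K)\le1$.

Suppose that $nK$ bounds a surface of genus $g$, and let $D$ be given by Theorem~\ref{gilmer}. Then $\dim D\ge2n-g$. Call a summand {\em broken} if one of its functions $x',y,w$ is not identically zero on $D$, and let $v$ be the number of broken summands. Let $\Psi$ be the sum of $\delta(x')+\delta(y)+\delta(w)$ over all summands. The copies of $J'$ contribute $M\Psi$ to the signature, and the mean of $\Psi$ on $D$ is at least $v/2$. So there is an affine subspace $A\subset D$, of codimension at most $3v$, on which all the functions $x',y,w$ are constant and $\Psi\ge v/2$.

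Some $\dim A$ of the functions $x$ are coordinates on $A$. Choose $\chi\in A$ at which these are all 1. By Lemma~\ref{sharp}, at least $\dim A-v$ of the unbroken copies of $G(R)$ contribute 4 to the signature, and no unbroken copy contributes a negative amount. Therefore
$$4g\ge\sigma(nK,\chi)\ge4(2n-g-4v)-C_0v+Mv/2\ge8n-4g,$$
and $g\ge n$.
\end{proof}

\section{Tiles and Mosaics}\label{tiles}

This section is purely combinatorial. Fix $f$ as in Theorem~\ref{mainthm}. Choose an integer $L\ge1$ bounding $f$ on the standard basis vectors, and put $\kappa=1+rL$. For $u=(u_0,\ldots,u_r)\in\nn^{r+1}$ write $u'=(u_1,\ldots,u_r)$. Call $u$ {\em admissible} if $u_0\ge f(u')-\kappa$.

\subsection{A set of Wang tiles}
We use words whose letters are a blank, two brackets, a comma, the binary digits, and symbols $\tau_0,\ldots,\tau_r$. The {\em port} $[u]$ is the word listing the entries of $u$ in binary between brackets. A bottom word and a top word form a {\em legal pair} if, ignoring blanks outside ports, they are of one of three kinds.
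\begin{itemize}
\item {\em Leaf:} the top is $[u]$ with $0\ne u\in\{0,1\}^{r+1}$, and the bottom lists the $\tau_j$ with $u_j=1$.
\item {\em Branch:} the bottom is $[u][v]$ and the top is $[u+v]$, where $|u_j-v_j|\le1$ for all $j$ and $u+v$ is admissible.
\item {\em Root:} the bottom is $[u]$ with $u_0\ge f(u')$, and the top is empty.
\end{itemize}
The vector in a top port is always admissible. By our hypothesis on $f$, legality can be decided in polynomial time.

A Wang tile is a unit square with labeled sides. A side labeled by one of the letters above is called {\em outer}, and any other side {\em inner}. A {\em gate} is a side labeled by an opening bracket or by some $\tau_j$. A {\em tiled rectangle} is a rectangular array of tiles with agreeing inner labels in its interior and outer labels on its boundary.

\begin{lem}\label{wang}
There is a finite set of Wang tiles with the following properties.
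\begin{enumerate}
\item[(W1)] Each tile has an inner horizontal side and an inner vertical side. The label of an inner side determines which of the two adjacent sides are outer. Vertical outer sides are blank, and the $\tau_j$ occur only on bottom sides.
\item[(W2)] A horizontal strip of tiles, joined along agreeing inner sides, has at most $r+1$ gates.
\item[(W3)] The bottom and top words of a tiled rectangle form a legal pair.
\item[(W4)] Every legal pair, followed by suitably many blanks, occurs on a tiled rectangle of area polynomial in the lengths of the two words. The parity of the height can be prescribed.
\end{enumerate}
\end{lem}

\begin{proof}
Take a nondeterministic one-tape Turing machine that guesses a top word, checks legality, and accepts with only the top word left on its tape. It needs polynomial time and space, and we allow it to idle. Encode its space-time diagrams by Wang tiles in the usual way~\cite{rob}: horizontal sides record the tape symbols and the head with its state, and vertical sides record moves of the head. Add tiles for a bottom strip, which copies a word onto the tape and starts one head at the left end. Add tiles for a top strip, which requires an accepting state and copies out the tape. Finally, let each inner label record which adjacent sides are outer, and let the inner vertical labels in the bottom and top strips count the gates passed so far, from $0$ to at most $r+1$.
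\end{proof}

\subsection{Types and colors}
From now on a {\em tile} is one of the polygons listed below, oriented counterclockwise. Each corner has a {\em type} $(P,Q)$ with $P,Q\in\zz^2/2\zz^2$. We arrange the sixteen types in a $4\times4$ array, with $P$ constant along a {\em row} and $Q$ constant along a {\em column}. If a unit square has {\em position} $P$, meaning that its lower left corner is congruent to $P$, then its corner congruent to $Q$ has type $(P,Q)$. The corners of a square thus form a row.
\begin{itemize}
\item A {\em machine square} is one of the Wang tiles, in any of the four positions.
\item A {\em toll} is a square in position $(0,1)$, with top labeled $\tau_0$ and other sides blank.
\item A {\em token of kind $j$}, for $1\le j\le r$, is a bigon. Its top side is the segment from $(0,0)$ to $(1,0)$, labeled $\tau_j$, and its other side is blank. Its left and right corners have types $((0,1),(0,0))$ and $((1,1),(1,0))$.
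\item A {\em filler} has one corner, of any type, and one blank side.
\end{itemize}
A side that is not blank is {\em marked}. Its {\em color} consists of its label and its class, as a segment, modulo translation by $2\zz^2$. Its {\em sign} is $+$ for a top or right side and $-$ for a bottom or left side. The color and sign of a marked side determine the types of its ends.

A {\em mosaic} is a disk obtained from some tiles by gluing all their marked sides in pairs of the same color and opposite signs, so that the corners meeting at any point have distinct types in a single column.

\begin{lem}\label{mosaic}
There is an integer $C_2$ with the following property. If $0\ne a\in\nn^r$ and $u_0$ is an integer with $f(a)\le u_0\le L|a|$, then there is a mosaic consisting of $a_j$ tokens of kind $j$ for each $j$, exactly $u_0$ tolls, and at most $C_2|a|$ machine squares.
\end{lem}

\begin{proof}
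Start with $u=(u_0,a)$. Whenever a vector $v$ has an entry larger than 1, split it as $\lfloor v/2\rfloor+\lceil v/2\rceil$. This gives a binary tree whose leaves are nonzero vectors in $\{0,1\}^{r+1}$. A vector $v$ at depth $i$ is obtained by rounding the entries of $u/2^i$ up or down. It is admissible, since
$$v_0\ge u_0/2^i-1\ge f(a/2^i)-1\ge f(v')-\kappa.$$

Choose a tiled rectangle for the root and for each branch and leaf of the tree. In each bottom word, separate the two ports, or the successive letters $\tau_j$, by single blanks. Glue the rectangles abstractly along corresponding ports. A position for the root determines positions for all the squares. In each leaf, adjust the parity of the height and the number of blanks before the top port so that the letters $\tau_j$ lie on squares in position $(0,0)$. Attach a token or a toll to each such letter. We have glued disks along disjoint boundary arcs in the pattern of a tree, and the result is a mosaic.

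Let $n$ be least with $2^n\ge L|a|$. At depth $i\le n$ there are at most $2^i$ vectors, with entries at most $2^{n-i}$. By (W4), the area of each corresponding rectangle is bounded by a fixed polynomial in $n-i$. The total area is therefore at most a constant times $2^n$.
\end{proof}

\subsection{Arrangements with errors}
An {\em assembly} of a finite collection of tiles is a family of disjoint four-element sets of corners, called {\em vertices}, such that the types in each vertex form a row or a column. No planarity is assumed. Two marked sides are {\em matched} if they have the same color and opposite signs, and join the same two distinct vertices. A tile is {\em faulty} if it has a corner that is in no vertex, or a marked side that joins two distinct vertices and is not matched.

\begin{thm}\label{robust}
Let $C_1=(4r+5)\kappa$. Suppose that a collection of tiles contains exactly $a_j$ tokens of kind $j$ for each $j$. In any assembly with $d$ faulty tiles, at least $f(a)-C_1d$ tolls have their marked side matched.
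\end{thm}

\begin{proof}
If two sides are matched, then at each of their two vertices we see corners from different rows. Both vertices are therefore columns, and the sides are paired left end to left end, or bottom end to bottom end. Since a vertex has at most one corner of each type, a side is matched with at most one other.

Call a machine square {\em sound} if it is not faulty and has a matched side. Then all of its marked sides are matched. Indeed, a marked side adjacent to a matched one has an end in a column. That column contains only one corner of the square, so the side joins distinct vertices and must be matched. By (W1) this reaches every marked side. In particular, the neighbor of a sound square across an inner side is either sound or faulty.

\vskip.05in
\noindent{\em Recovering rectangles.} A {\em node} is a tiled rectangle of sound squares joined along matched sides. We claim that all but at most $2(r+1)d$ of the matched gates of machine squares lie on nodes.

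Start from such a gate, say on a bottom side, and explore as follows, stopping if a faulty square is met. First follow inner sides to the left and right. By (W2) the strip cannot close up, so it ends at outer sides. By (W1) all of its bottom sides are outer and all of its top sides are inner. Next pass to the upper neighbors. These form a strip of the same length. To see this, use (W1) and note that the right neighbor of an upper neighbor and the upper neighbor of a right neighbor have corners of the same type in a common vertex, and so coincide. Continue upward. No square is repeated, since passage to the upper neighbor is injective and never returns to the first strip. We eventually reach outer top sides and have found a node. A gate on a top side is handled in the same way.

If the exploration stops at a faulty square, then the original strip is recovered from that square by moving straight up or straight down to an outer side. By (W2), each faulty square accounts for at most $2(r+1)$ gates. This proves the claim.

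Suppose that the gate of a port on one node is matched with a gate on a node. The same comparison of corner types shows, one side at a time, that the two ports are matched along their whole length. They therefore carry the same vector. Call the remaining ports on nodes {\em loose}. There are at most $2(r+1)d$ of these.

Let $n_j$ be the number of letters $\tau_j$ on nodes. Then $n_0$ is at most the number of matched tolls. The two corners of a token lie in no common row or column, so a token that is not faulty is matched with a gate. Hence
\begin{equation}\label{tokens}
a_j-(2r+3)d\le n_j\le a_j\qquad(1\le j\le r).
\end{equation}

\vskip.05in
\noindent{\em Counting.} Choose a linear function $\lambda\le f$ with $\lambda(a)=f(a)$. Its coefficients have absolute value at most $L$. Put
$$\ell(u)=u_0-\lambda(u'),\qquad\psi(u)=\min(\ell(u),\kappa).$$
Give a port $[u]$ the value $\psi(u)$, and give $\tau_j$ the value of $\ell$ on the $j$th basis vector. On every node, the total value of the bottom is at least that of the top. For a leaf this says $\ell(u)\ge\psi(u)$, and for a root it says $\psi(u)\ge0$. For a branch we need $\psi(u)+\psi(v)\ge\psi(u+v)$. This is clear if $\ell(u),\ell(v)\le\kappa$. Otherwise one of the two exceeds $\kappa$, and the other is positive because $|\ell(u)-\ell(v)|\le\kappa$. The left side is then at least $\kappa$.

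Add these inequalities over all nodes. Ports that are not loose cancel. A loose bottom port has value at most $\kappa$, and a loose top port has value at least $-\kappa$ by admissibility. Thus
$$n_0-\lambda(n_1,\ldots,n_r)\ge-2(r+1)\kappa d.$$
By~\eqref{tokens}, $\lambda(n_1,\ldots,n_r)\ge f(a)-(2r+3)\kappa d$, and the theorem follows.
\end{proof}

\section{Knots from Tiles}\label{knots}

\subsection{Tile knots}
Let $\calw$ be the abelian group generated by the types and the colors, subject to the relations that each row and each column of types sums to zero. It is the direct sum of $\zz^3\otimes\zz^3$ and the free abelian group on the colors. We can therefore choose a homomorphism $h\colon\calw\to\zz$ that is nonzero on every nonzero element expressible as a signed sum of at most 512 generators.

A {\em mark} is a corner or a marked side. The {\em weight} $\wt(\mu)\in\calw$ of a corner $\mu$ is its type, and the weight of a marked side is its color multiplied by its sign.

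To define the {\em tile knot} of a tile, take the polygon knot with twist $-33$ at corners of type $(P,P)$ and twist $11$ at all other corners. Then, at each mark $\mu$, tie the knot $h(\wt(\mu))J$ in the two twisted strands of the corner or in the band of the side. Negative multiples are multiples of $-J$.

Write $z_\mu$ for the function $z_c$ if $\mu$ is the corner $c$, and for $z_c-z_{c'}$ if $\mu$ is the side from $c$ to $c'$. By fact (2) of Section~\ref{back}, the knot tied at $\mu$ contributes $Mh(\wt(\mu))\phi(z_\mu)$ to the Casson-Gordon signature.

Every row and every column has twists $11,11,11,-33$, and the four knots tied there have slice sum. So the closure of the product of the four corner tangles, in any order, is the split union of an unknot and the untwisted 2--parallel of a slice knot. It bounds three disjoint disks in $B^4$. In particular, cutting the four bands of a square shows that its tile knot has 4--genus at most 1.

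\begin{lem}\label{planar}
Suppose that the corners of some tiles are partitioned into $n$ vertices, each a row or a column. Let $\Gamma$ be the bipartite graph with an edge for each corner, joining its tile to its vertex. Assume that $\Gamma$ is connected and is embedded in $S^2$ respecting the cyclic order at each tile. Assume also that each complementary region faces either only blank sides, or exactly two sides, of the same color and opposite signs. Then the connected sum of the tile knots bounds a smooth surface of genus $n$.
\end{lem}

\begin{proof}
Divide $S^2$ into disks, one for each tile, vertex and region. A tile disk meets vertex disks along arcs corresponding to its corners, and region disks along arcs corresponding to its sides. In $S^2\times D^2\subset S^4$, place over each of these arcs the corresponding tangle of the tile knot. Place the trivial 3--braid over each arc separating a vertex disk from a region disk. Every disk $\Delta$ now determines a link in $\partial(\Delta\times D^2)$, which we fill in as follows.

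For a tile, take the cone on the tile knot. For a vertex, take the three disks described above. A region facing $k$ blank sides gives an unlink of $k+1$ components, which we fill with disks. For a region facing two marked sides, the two side tangles are reflections of each other, because $J$ is reversible. The link then bounds the product of one of them with an interval. This is again $k+1$ disks, with $k=2$.

Adjacent disks induce opposite orientations on their common tangles, so the union is a closed oriented surface. It is connected because $\Gamma$ is. Let there be $n_1$ tiles and $n_2$ regions. Euler's formula for $\Gamma$ gives $n_1+n_2=2+3n$. The $3n$ disks over vertices are each attached to the cones along four arcs. There are $4n$ sides in all, so there are $4n+n_2$ disks over regions, each attached along a circle. The Euler characteristic is
$$n_1+(3n-12n)+(4n+n_2)=2-2n.$$
Remove a neighborhood of a tree on the surface containing the cone points. What remains is a surface of genus $n$ in a 4--ball, bounded by the connected sum or its mirror image.
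\end{proof}

The lemma applies to a mosaic once its boundary vertices are completed to columns by fillers placed in the outside region. It also applies to four fillers that form a row or a column. In these cases, as for a single square, {\em the genus is one quarter of the number of corners}.

\subsection{Switches and counterweights}
To impose an {\em exclusion} on two bands $\beta$ and $\beta'$, isotope the knot so that they run side by side through a ball that is disjoint from all other modifications. In this ball tie $J'$ in $\beta$, then $J'$ in $\beta'$, and then $-J'$ in the two bands together. This adds $M$ times
\begin{equation}\label{excl}
\delta(\beta)+\delta(\beta')-\delta(\beta\pm\beta')
\end{equation}
to the signature. The expression~\eqref{excl} is zero where either $\beta$ or $\beta'$ vanishes and is at least 1 elsewhere. If one of the two bands is cut, the other is left tied in $J'\#-J'$, which a concordance removes.

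Let $N=4000C_1$. A {\em switch} is built from the connected sum of $G(R)$ and $N$ toll knots. Let $\xi_1,\ldots,\xi_N$ be the bands on the marked sides of the tolls. Tie $J'$ in $w$, and impose an exclusion on every pair in
$$\{x,\xi_1,\ldots,\xi_N\}\times\{x',y\}.$$
A {\em counterweight} is the knot $G(Z)$ with $J'$ tied in $x'$ and in each of the four bands of $Z$.

\begin{lem}\label{switch}
A switch bounds a smooth surface of genus $N$. It also has a smooth cobordism of genus 1 to the connected sum of its $N$ toll knots. A counterweight bounds a smooth surface of genus 1.
\end{lem}

\begin{proof}
For the first surface, cut $x$, $w$, and all four bands of every toll. This undoes the surgeries and, up to concordance, the exclusions. These $4N+2$ saddles leave a link that bounds $2N+3$ disjoint disks, which gives genus $N$.

For the cobordism, cut $x'$, $y$ and $w$. Again the surgeries and exclusions are undone. After three saddles and a concordance we have the sum of the toll knots and a split unknot, which we cap off.

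For a counterweight, cut $x'$ and the four bands of $Z$. These five saddles leave a 4--component unlink.
\end{proof}

\subsection{The knots $K_j$}
Choose $M\ge964\,p(N+4)C_0$, and put $C_3=4(C_2+L+1)$. Take the connected sum of the following knots, where tiles stand for their tile knots:
\begin{itemize}
\item $N$ tokens of kind $j$, each accompanied by the six fillers that complete its corners to two columns;
\item $L$ switches;
\item $C_2N$ copies of every machine square;
\item $C_3N$ fillers of every type.
\end{itemize}
The corners of all these tiles, including the tolls in the switches, can be partitioned into rows and columns. Let $q_1$ be the number of parts, which does not depend on $j$. Add $q_1$ counterweights to the connected sum and call the result $K_j$. Set $B=2q_1$.

\begin{lem}
Each $K_j$ is algebraically slice.
\end{lem}

\begin{proof}
Tying a knot in a band does not affect the algebraic concordance class. Tying a knot in two parallel strands adds the class of its $(2,1)$--cable, and that class depends additively on the knot~\cite{lit,lm}. The contributions of the knots tied at corners therefore cancel in each row and column. The torus knots in each row or column sum to $-Z$. By Lemma~\ref{sharp}, each copy of $G(R)$ is algebraically slice and each counterweight has the class of $Z$.
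\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

Fix $0\ne a\in\nn^r$. Put $K=a_1K_1\#\cdots\#a_rK_r$ and $q=q_1|a|$. The tiles of $K$ have $4q$ corners in all, and include $Na_j$ tokens of kind $j$. There are $q$ counterweights and $n=L|a|$ switches. We must show that $g_4(K)=2q+\lceil f(a)\rceil$.

\subsection{The upper bound}
The counterweights bound surfaces of total genus $q$. Since $\lceil f(a)\rceil\le n$, we can apply the cobordism of Lemma~\ref{switch} to $\lceil f(a)\rceil$ of the switches. This costs genus $\lceil f(a)\rceil$ and frees $N\lceil f(a)\rceil\ge f(Na)$ tolls.

By Lemma~\ref{mosaic}, these tolls, all of the tokens, and some of the available machine squares form a mosaic. It has at most $C_3N|a|$ vertices, so there are enough fillers to complete them to columns.

Counting the unused fillers by type gives a nonnegative integer matrix. It has the form $(\rho_P+\rho'_Q)$, since this is true of the count of all corners, of those in the completed mosaic, and of those in each unused square. Normalizing so that $\min\rho_P=0$, we see that the unused fillers can be partitioned into rows and columns.

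The completed mosaic, these groups of fillers, the unused machine squares, and the remaining switches each bound a surface whose genus is one quarter of their number of corners. Together they contribute genus $q$. Hence $g_4(K)\le2q+\lceil f(a)\rceil$.

\subsection{The lower bound}
Suppose that $K$ bounds a locally flat surface of genus $g$. The $p$--primary part of $H_1(\Sigma(K))$ is a $\zz_p$--vector space of dimension $4q+4n+6q$. So Theorem~\ref{gilmer} gives a subspace $D$ with
\begin{equation}\label{dimD}
g\ge5q+2n-\dim D.
\end{equation}
In what follows, corners and marks are those of the tiles, and not those of the copies of $Z$. We have
$$\sigma(K,\chi)=\sigma_0(\chi)+M\big(\Phi(\chi)+\Psi(\chi)\big),\qquad\Phi=\sum_{\text{marks }\mu}h(\wt(\mu))\,\phi(z_\mu).$$
Here $\sigma_0$ is the sum of the signatures of the $4q$ torus knots, the $n$ copies of $G(R)$ and the $q$ copies of $G(Z)$. The function $\Psi$ is a sum of nonnegative terms: one term $\delta(\beta)$ for each band $\beta$ in which $J'$ was tied by itself, and one term~\eqref{excl} for each exclusion.

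\vskip.1in
\noindent{\em Step 1: Choosing an affine subspace.}
Call a switch or counterweight {\em broken} if one of its terms in $\Psi$ is not identically zero on $D$, and let $v$ be the number of broken ones. Such a term has mean at least $1-2/p>1/2$ on $D$. On an unbroken switch, $w$ vanishes on $D$, and so does one member of each excluded pair. Call that switch {\em on} if $x'$ and $y$ both vanish on $D$. Otherwise call it {\em off}; in that case $x$ and all the $\xi_i$ vanish on $D$. Let $n_{\rm on}$ and $n_{\rm off}$ count the two kinds. On an unbroken counterweight, $x'$ vanishes on $D$ and the four coordinates of $Z$ agree on $D$. We denote their common value by $z$.

Since $\phi(0)=0$ and $\phi$ has mean zero, $\Phi$ has mean zero on $D$. So $\Phi+\Psi$ has mean at least $v/2$. Fix the values of $x,x',y,w,\xi_1,\ldots,\xi_N$ for each broken switch, and of all six coordinates of each broken counterweight, so that the mean of $\Phi+\Psi$ is still at least $v/2$. This gives an affine subspace $A\subset D$, of codimension at most $(N+4)v$, on which $\Psi$ is constant.

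Divide the marks $\mu$ for which $z_\mu$ is nonconstant on $A$ into {\em classes}, two marks being in the same class if the linear parts of their functions on $A$ are proportional. The terms of $\Phi$ from one class add up to an integer-valued function of a single $z_\mu$. If that function is not constant, replace $A$ by a level set of $z_\mu$ on which it is largest. The mean of that function increases by at least $1/p$. The mean of every other term is unchanged, since a function from another class remains nonconstant and hence equidistributed. Now form the classes again and repeat.

After some number $k_1$ of steps, the sum over every class is constant on $A$. That constant is zero, as each of its terms has mean zero. Put $k=(N+4)v+k_1$. Then $A$ has codimension at most $k$ in $D$, and $\Phi+\Psi$ is constant on $A$, with
\begin{equation}\label{gain}
\Phi+\Psi\ge\frac v2+\frac{k_1}p\ge\frac{k}{p(N+4)}.
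\end{equation}

\vskip.1in
\noindent{\em Step 2: Finding an assembly.}
Call a class {\em small} if it has at most 128 marks. Since $|\phi|\le4$, the choice of $h$ implies that for a small class
\begin{equation}\label{rel}
\sum_{\mu\text{ in the class}}\phi(z_\mu(\chi))\wt(\mu)=0\ \text{ in }\calw,\qquad\text{for all }\chi\in A.
\end{equation}

Suppose that a small class contains a corner $c$ and has at most four corners. Take any $\chi\in A$ with $z_c(\chi)=\pm1$. The coefficients of the types in~\eqref{rel} form a matrix $(\rho_P+\rho'_Q)$ with at most four nonzero entries, and the entry at the type of $c$ is at least $4-3>0$. Such a matrix is supported on a single row or column and is constant there. (This is clear if $\rho$ is constant. If not, every column has exactly one nonzero entry, which forces $\rho'$ to be constant.) So the class has exactly four corners, forming a row or a column. Moreover, each of them, say $c'$, has $z_{c'}=\pm1$ wherever $z_c=\pm1$. Since $z_{c'}$ is a nonconstant affine function of $z_c$, it follows that $z_{c'}=z_c$ or $z_{c'}=-z_c$ on $A$.

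Among the classes that contain corners, choose a maximal set $\cali$ whose linear parts are independent. We define an assembly by taking one vertex for each small class in $\cali$ that has exactly four corners. Call a corner {\em bad} if it is in no vertex, and a marked side {\em bad} if it has a bad end. Call the other marks {\em good}. If $b$ is the number of bad corners, there are at most $3b$ bad marks.

By independence, the good marks in one class either are all supported on one vertex, or are all sides joining the same two vertices. In either case there are at most eight of them. A class that is not small therefore has more than 120 bad marks, and there are at most $b/40$ such classes. A small class in $\cali$ that does not give a vertex has at least five corners, all bad. Hence
\begin{equation}\label{rank}
|\cali|\le\frac{4q-b}4+\frac b5+\frac b{40}=q-\frac b{40}.
\end{equation}

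Let $\mu$ be a marked side joining two distinct vertices. Then $z_\mu$ is nonconstant on $A$. Suppose that its class has no bad mark. The class is then small and consists of sides joining the same two vertices. At most two of these have the color and sign of $\mu$, because that information determines the types of their ends. Where $z_\mu=1$, their values of $\phi$ have positive sum. By~\eqref{rel}, the class also contains a side of the same color and opposite sign, so $\mu$ is matched.

At most $8\cdot3b$ good marks share a class with a bad mark. So the assembly has at most $b+24b$ faulty tiles. By Theorem~\ref{robust}, at least $Nf(a)-25C_1b$ tolls are matched. The function $\xi_i$ of a matched toll is nonconstant on $A$, so its switch is on or broken. Dividing by $N=4000C_1$, we obtain
\begin{equation}\label{on}
n_{\rm on}+v\ge f(a)-\frac b{160}.
\end{equation}

\vskip.1in
\noindent{\em Step 3: Combining the two inequalities.}
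Choose one function $z_c$ from each class in $\cali$. Their linear parts span those of all the corners. We can thus extend them to a system of affine coordinates on $A$ using only the following: $x$ for switches that are on, $x'$ and $y$ for switches that are off, and $x$ and $z$ for unbroken counterweights. Let $t\le n_{\rm on}$ be the number of switches whose $x$ is chosen. Let $b'$ be the number of counterweights from which fewer than two coordinates are chosen. By~\eqref{rank},
$$\dim D\le k+\Big(q-\frac b{40}\Big)+t+2n_{\rm off}+(2q-b').$$
Put $\gamma=g-2q$. Since $n\ge n_{\rm on}+n_{\rm off}$, inequality~\eqref{dimD} gives
\begin{equation}\label{first}
\gamma\ge2n_{\rm on}-t+\frac b{40}+b'-k.
\end{equation}

Let $\chi\in A$ be the point at which the chosen coordinates named $x$ are 1 and all the other chosen coordinates are 0. Every good corner has $z_c(\chi)=0$. By~\eqref{torus}, each of the $q-b/4$ vertices contributes $2(3\cdot6-16)=4$ to $\sigma_0(\chi)$. By Lemma~\ref{sharp}(b), so do $t$ of the switches and $q-b'$ of the counterweights. In any other unbroken switch, each copy of $R$ has a vanishing coordinate, so the contribution is nonnegative by Lemma~\ref{sharp}(a). At most $b+b'+v$ summands remain, and each contributes at least $-C_0$. With~\eqref{gain}, this gives
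$$4g\ge\sigma(K,\chi)\ge(4q-b)+4t+4(q-b')-C_0(b+b'+v)+\frac{Mk}{p(N+4)}.$$
Using $C_0\ge4$, $v\le k$ and the choice of $M$, we conclude that
\begin{equation}\label{second}
\gamma\ge t-C_0(b+b')+240\,C_0k.
\end{equation}

Let $\theta=1/(80C_0)$, and add $\theta$ times~\eqref{second} to~\eqref{first}. Since $t\le n_{\rm on}$, the result is
$$(1+\theta)\gamma\ge(1+\theta)n_{\rm on}+\frac b{80}+2k.$$
Therefore $\gamma\ge n_{\rm on}+b/160+v$, which is at least $f(a)$ by~\eqref{on}. As $\gamma$ is an integer, $g\ge2q+\lceil f(a)\rceil$. This completes the proof of Theorem~\ref{mainthm}.\qed

\section{Consequences for the Stable 4--Genus}

\begin{proof}[Proof of Corollary~\ref{irr}]
Apply Theorem~\ref{mainthm} with $r=1$ and $f(n)=\alpha|n|$. The hypothesis is clear when $\alpha$ is rational. In the other cases the digits of $\alpha$ can be computed in polynomial time, and there is a constant $C$ with $|\alpha-m/n|>n^{-C}$ for all integers $m$ and all $n\ge2$. This is Liouville's inequality for algebraic $\alpha$ and a theorem of Mahler~\cite{mah} for $\pi$. So $O(\log n)$ digits of $\alpha$ determine $\lceil\alpha n\rceil$.
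\end{proof}

When $\alpha$ is irrational, this knot satisfies $g_{st}(K)<g_4(nK)/n$ for every $n>0$.

\begin{proof}[Proof of Corollary~\ref{round}]
Take $f$ to be the Euclidean norm on $\rr^2$. For nonnegative rational $a_1$ and $a_2$ we get
$$g_{st}(a_1K_1+a_2K_2)=B(a_1+a_2)+\sqrt{a_1^2+a_2^2}.$$
The part of the unit sphere in the first quadrant is thus a strictly convex arc.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{undec}]
Given a Turing machine, let $\alpha=1-2^{-T}$ if it halts after exactly $T\ge1$ steps, and let $\alpha=1$ if it never halts. In the first case $\lceil\alpha n\rceil=n-\lfloor n/2^T\rfloor$. In both cases, then, $\lceil\alpha n\rceil$ is found by running the machine for $\log_2n$ steps.

Our construction is effective. The integer $m$, the constant $C_0$, and the knots of which $J$ and $J'$ are multiples do not depend on $f$. We may take $L=1$. The Wang tiles, the polynomial in (W4), and the remaining constants can be computed from the given machine. We thus obtain a diagram of a knot $K$ with $g_4(nK)=Bn+\lceil\alpha n\rceil$. It has $g_4(K)=B+1$, and it satisfies $g_4(nK)=ng_4(K)$ for all $n$ exactly when the machine does not halt.
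\end{proof}

\begin{thebibliography}{99}

\bibitem{cal} D. Calegari, {\em Stable commutator length is rational in free groups}, J. Amer. Math. Soc. {\bf 22} (2009).

\bibitem{cg} A. Casson and C. Gordon, {\em Cobordism of classical knots}, in \`A la recherche de la topologie perdue, Progr. Math. {\bf 62}, Birkh\"auser, 1986.

\bibitem{cl} J. C. Cha and C. Livingston, {\em Knot signature functions are independent}, Proc. Amer. Math. Soc. {\bf 132} (2004).

\bibitem{cgg} J.-R. Chazottes, J.-M. Gambaudo and F. Gautero, {\em Tilings of the plane and Thurston semi-norm}, arXiv:1205.5118.

\bibitem{gil} P. Gilmer, {\em On the slice genus of knots}, Invent. Math. {\bf 66} (1982).

\bibitem{hm} M. Hochman and T. Meyerovitch, {\em A characterization of the entropies of multidimensional shifts of finite type}, Ann. of Math. {\bf 171} (2010).

\bibitem{ilt} D. Iltgen, {\em A lower bound on the stable 4--genus of knots}, Algebr. Geom. Topol. {\bf 22} (2022); corrected version, arXiv:2005.10197.

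\bibitem{kl} S.-G. Kim and C. Livingston, {\em Knot mutation: 4--genus of knots and algebraic concordance}, arXiv:math/0310100.

\bibitem{lit} R. Litherland, {\em Cobordism of satellite knots}, in Four-Manifold Theory, Contemp. Math. {\bf 35}, Amer. Math. Soc., 1984.

\bibitem{liv} C. Livingston, {\em The stable 4--genus of knots}, Algebr. Geom. Topol. {\bf 10} (2010), 2191--2202.

\bibitem{lm} C. Livingston and P. Melvin, {\em Abelian invariants of satellite knots}, in Geometry and Topology, Lecture Notes in Math. {\bf 1167}, Springer, 1985.

\bibitem{mah} K. Mahler, {\em On the approximation of $\pi$}, Indag. Math. {\bf 15} (1953).

\bibitem{mes} R. Meshulam, {\em On subsets of finite abelian groups with no 3--term arithmetic progressions}, J. Combin. Theory Ser. A {\bf 71} (1995).

\bibitem{rob} R. M. Robinson, {\em Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. {\bf 12} (1971).

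\bibitem{zhu} D. Zhuang, {\em Irrational stable commutator length in finitely presented groups}, J. Mod. Dyn. {\bf 2} (2008).

\end{thebibliography}

\end{document}
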